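\documentclass[12pt,leqno]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\S{{\mathbb S}}
\def\P{{\rm P}}
\def\cR{{\mathcal R}}
\def\cN{{\mathcal N}}
\def\THH{{\rm THH}}

\numberwithin{equation}{section}

\title{\sc Gottlieb groups of spheres and a power saving in the suspension theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\maketitle

{\bf Abstract.} Let $k\ge 0$ and $n>2^{48}(k+2)^6$, and suppose that the interval $[n+k/2,\,n+k+2]$ contains no power of two. We prove that the stabilization $\pi_{2n+k}(E^nX)\to\pi^S_{n+k}(X)$ is onto for every pointed CW-complex $X$. Freudenthal's theorem gives this for $k<0$. Without the condition on powers of two, the cokernel is annihilated by $32$. Under the stated conditions, it follows that the Gottlieb group $G_{n+k}(\S^n)$ is the kernel of the map $\pi^S_k\to\pi^S_{n+k}(\R\P^\infty/\R\P^{n-1})$ induced by the bottom cell.

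\section*{Introduction}

A class $\alpha\in\pi_i(X)$ belongs to the Gottlieb group $G_i(X)$ if the map $\alpha\vee{\rm id}_X$ extends over $\S^i\times X$ \cite{G}. For $X=\S^n$ this means that the Whitehead product $[\iota_n,\alpha]$ vanishes. Golasi\'nski and Mukai \cite{GM} computed $G_{n+k}(\S^n)$ for $k\le 13$, leaving two cases open in the published version. Whitehead products in further low stems are treated by Mahowald \cite{M1} and Mukai \cite{Mu}. The answers in \cite{GM} depend on congruences for $n$, with exceptional families such as $n=2^i-3$, $2^i-5$ and $2^i-7$.

The obstacle to a general answer is that one has to know which elements of the stable stem $\pi^S_{n+k}$ desuspend to $\S^n$, and this group is unknown for large $n$. For rotation groups the corresponding question was settled by Barratt and Mahowald \cite{BM}. Here we settle it for spheres, and for all iterated suspensions, when $k$ is at most a fixed power of $n$ and $n$ is not just below a power of two. Writing $E$ for the suspension, we show in Theorem \ref{susp}:

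\medskip

{\em Let $k\ge 0$ and $n>2^{48}(k+2)^6$. For every pointed CW-complex $X$, the cokernel of
$$E^\infty:\pi_{2n+k}(E^nX)\longrightarrow\pi^S_{n+k}(X)$$
is annihilated by $32$. It is zero unless $n=2^i-c$ with $k/2\le c\le k+2$.}

\medskip

Thus, outside a set of stems $m$ of density zero, all of $\pi^S_m$ is born on a sphere whose dimension is smaller than Freudenthal's bound by a constant multiple of $m^{1/6}$. For comparison, the James period of the relevant stunted projective space is about $2^{k/2}$, which exceeds $n$ as soon as $k$ is larger than about $2\log_2n$.

Section 1 recalls the metastable exact sequence and the norm construction. In Section 2 we state the main result, Theorem \ref{main}, which concerns the quadratic construction on an arbitrary connective spectrum. From it we deduce the suspension theorem and the description of $G_{n+k}(\S^n)$ (Theorem \ref{Gott}).

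Theorem \ref{main} is proved in Sections 3 and 4 by lifting a Hopf invariant through a Postnikov tower. Each step uses up some of the available suspensions, and the point is to show that it uses very few. Section 3 reduces one step to a question about the cobar complex of a polynomial Hopf algebra on one primitive generator. Section 4 answers that question and carries out the induction.

The closest earlier work in method is that of Hahn and Wilson \cite{HW}. They found this cobar complex, over $\F_2$, in the homotopy of the norm of $H\F_2$, and their calculation suggested the present approach. To handle higher torsion we use topological Hochschild homology relative to $S[z]$, due to Bhatt, Morrow and Scholze \cite{BMS} and developed by Krause and Nikolaus \cite{KN}. The relative norm below is a version of a construction of Lindenstrauss and McCarthy \cite{LM}.

The constants $2^{48}$ and $32$ and the exponent $6$ have not been optimized. We do not determine the Gottlieb groups in the exceptional dimensions.

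\section{Preliminaries on Hopf invariants and norms}

Spaces are pointed CW-complexes, $S$ is the sphere spectrum and $\sharp$ denotes the order of an element. For a space or spectrum $Y$, let $D_2Y=(Y\wedge Y)_{hC_2}$. If $Y$ is a connected space, the James--Hopf map induces a homomorphism $H:\pi^S_i(Y)\to\pi^S_i(D_2Y)$. It commutes with suspension by way of the map $ED_2Y\to D_2EY$ given by the diagonal of $\S^1$ \cite{Ku}. If $Y$ is $(n-1)$-connected and $i\le 3n-3$, there is an exact sequence
\begin{equation}\label{EHP}
\pi_i(Y)\xrightarrow{E^\infty}\pi^S_i(Y)\xrightarrow{H}\pi^S_i(D_2Y)\xrightarrow{P}\pi_{i-1}(Y);
\end{equation}
see \cite{Mi}, and \cite{Kl,Ne} for recent treatments.

Put $\P_n=\R\P^\infty/\R\P^{n-1}$, so that $D_2\S^n=E^n\P_n$, and let $i_n:\S^n\to\P_n$ be the bottom cell. For $k\le n-3$ we identify $\pi_{n+k}(\S^n)$ with $\pi^S_k$. Then
\begin{equation}\label{Wh}
P({i_n}_*\alpha)=\pm[\iota_n,\iota_n]\circ E^{n-1}\alpha=\pm[\iota_n,\alpha]
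\quad\mbox{for}\ \alpha\in\pi^S_k.
\end{equation}

We use genuine $C_2$-spectra, for which our reference is \cite{HHR}. Write $Y^e$ for the underlying spectrum of $Y$, $\Phi Y$ for its geometric fixed points and $L$ for the sign representation. Set
$$\pi_{d,w}(Y)=\pi_d\big((Y\wedge S^{(d-w)L})^{C_2}\big),\qquad
\bar\pi_{d,w}(Y)=\pi_d\big((Y\wedge S^{(d-w)L})_{hC_2}\big).$$
The inclusion $S^0\to S^L$ induces on both an operator $a$ which lowers $w$ by one. It fits into an exact sequence
$$\pi_w(Y^e)\longrightarrow\pi_{d,w}(Y)\xrightarrow{\ a\ }\pi_{d,w-1}(Y)\longrightarrow\pi_{w-1}(Y^e),$$
and likewise for $\bar\pi$. The operator $a$ is zero on induced spectra $C_{2+}\wedge Z$. The colimit of $\pi_{d,w}(Y)$ along $a$ is $\pi_d(\Phi Y)$. Hence
\begin{equation}\label{Phi}
\pi_{d,w}(Y)\cong\pi_d(\Phi Y),\quad\mbox{if $Y^e$ is $w$-connected}.
\end{equation}
By isotropy separation, $\bar\pi_{d,w}(Y)\cong\pi_{d,w}(Y)$ if $\pi_d(\Phi Y)=\pi_{d+1}(\Phi Y)=0$.

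The norm $NX$ of a spectrum $X$ satisfies $(NX)^e=X\wedge X$ and $\Phi NX=X$. We have
\begin{equation}\label{D2}
\bar\pi_{m,m-p}(NX)=\pi_{m+p}(D_2E^pX),
\end{equation}
and $a$ corresponds to the map $ED_2E^pX\to D_2E^{p+1}X$.

More generally, let $\cR$ be a genuine commutative $C_2$-ring spectrum and $\Lambda=\cR^e$. The counit $N\Lambda\to\cR$ defines the relative norm
$$\cN M=\cR\wedge_{N\Lambda}NM$$
of a $\Lambda$-module $M$. For $\cR=S$ this is $N$. The functor $\cN$ is symmetric monoidal, and
$$\Phi\cN M=\Phi\cR\wedge_\Lambda M,\qquad(\cN M)^e=M\wedge_\Lambda\overline M,\qquad
\cN(M\wedge X)=\cN M\wedge NX,$$
where $\overline M$ is $M$ twisted by the involution of $\Lambda$. In particular,
$$\pi_{d,w}(\cN E^pM)=\pi_{d-p,w-2p}(\cN M).$$
The norm of a wedge is the wedge of the norms and of an induced spectrum. A cofiber sequence $M'\to M\to M''$ gives, by the usual filtration of a smash square, a cofiber sequence
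\begin{equation}\label{filt}
C_{2+}\wedge(M'\wedge_\Lambda\overline{M''})\longrightarrow\cN M/\cN M'\longrightarrow\cN M''.
\end{equation}
Since $a$ is zero on the first term, we obtain

\begin{lem}\label{lift}
If $y\in\pi_{d,w}(\cN M)$ maps to zero in $\pi_{d,w}(\cN M'')$, then $ay$ comes from $\pi_{d,w-1}(\cN M')$. The same holds for $\bar\pi$.
\end{lem}

We also need

\begin{lem}\label{tors}
If $X$ is connective and $w\ge 0$, then $2^wa=0$ on $\bar\pi_{d,w}(NX)$.
\end{lem}
{\bf Proof.} The homotopy orbit spectral sequence filters $\bar\pi_{d,w}(NX)$ by subquotients of the twisted homology groups $H_p(C_2;\pi_{w-p}(X\wedge X))$ for $0\le p\le w$. Those with $p>0$ are annihilated by $2$. The subgroup with $p=0$ is the image of $\pi_w(X\wedge X)$, which is annihilated by $a$.
\hfill$\square$

\section{The suspension theorem and Gottlieb groups of spheres}

For integers $n$ and $k\ge 0$, put
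$$I(n,k)=[\,n+k/2,\ n+k+2\,].$$
The following result is proved in Sections 3 and 4.

\begin{thm}\label{main}
Let $X$ be a connective spectrum, $k\ge 0$ and $2^{48}(k+2)^6\le t\le n$. Consider
$$a^t:\bar\pi_{n+k,k+t}(NX)\longrightarrow\bar\pi_{n+k,k}(NX).$$

{\em (1)} This map is zero if no integer in $I(n,k)$ is divisible by a power of two greater than $2t/5$.

{\em (2)} If $t=n-1$, this map is annihilated by $32$.
\end{thm}

For $t=n-1$ we have $3\cdot 2t/5>n+k+2$. So in that case the hypothesis of (1) says exactly that $I(n,k)$ contains no power of two.

\begin{thm}\label{susp}
Let $k\ge 0$.

{\em (1)} Let $X$ be any space and $n>2^{48}(k+2)^6$. The cokernel of
$$E^\infty:\pi_{2n+k}(E^nX)\longrightarrow\pi^S_{n+k}(X)$$
is annihilated by $32$. It is zero if $I(n,k)$ contains no power of two.

{\em (2)} Let $Y$ be an $(n-1)$-connected $t$-fold suspension of a connected space, where $2^{48}(k+2)^6\le t\le n$. If no integer in $I(n,k)$ is divisible by a power of two greater than $2t/5$, then $E^\infty:\pi_{2n+k}(Y)\to\pi^S_{2n+k}(Y)$ is onto.
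\end{thm}
{\bf Proof.} Let $Y=E^tZ$ be $(n-1)$-connected, with $Z$ connected. The spectrum $X'=E^{-n}\Sigma^\infty Y$ is connective. By (\ref{EHP}), the cokernel of $E^\infty$ is the image of $H$ on $\pi^S_{2n+k}(Y)$. Under (\ref{D2}), this homomorphism is the Hopf invariant for $Z$ followed by
$$a^t:\bar\pi_{n+k,k+t}(NX')\longrightarrow\bar\pi_{n+k,k}(NX').$$
So (2) follows from Theorem \ref{main}.(1). For (1), take $Z=EX$ and $t=n-1$, and use both parts of Theorem \ref{main}.
\hfill$\square$

\medskip

Taking $X=\S^0$ and $n=m-k$, we get

\begin{cor}
Let $2^i\le m+2<2^{i+1}$ and $0\le k\le m^{1/6}/512-2$. Every element of $32\pi^S_m$ desuspends to $\S^{m-k}$. If $k<2(m-2^i)$, every element of $\pi^S_m$ does.
\end{cor}

\begin{thm}\label{Gott}
Let $k\ge 0$ and $n>2^{48}(k+2)^6$, and suppose that $n$ is not of the form $2^i-c$ with $k/2\le c\le k+2$. Then $P:\pi^S_{n+k}(\P_n)\to\pi_{2n+k-1}(\S^n)$ is a monomorphism. In particular, $\sharp[\iota_n,\alpha]=\sharp({i_n}_*\alpha)$ for every $\alpha\in\pi_{n+k}(\S^n)$, and
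$$G_{n+k}(\S^n)=\ker\{{i_n}_*:\pi^S_k\longrightarrow\pi^S_{n+k}(\P_n)\}.$$
\end{thm}
{\bf Proof.} By Theorem \ref{susp}.(1), the map $H$ in (\ref{EHP}) is zero for $Y=\S^n$ and $i=2n+k$. Now apply (\ref{Wh}).
\hfill$\square$

\medskip

The right-hand side involves only the bottom $k+2$ cells of $\P_n$ and the stable stems up to $k$.

\section{Proof of Theorem \ref{main}, part I}

By Lemma \ref{tors}, the image of the map in Theorem \ref{main} is a $2$-group. So from now on everything is localized at $2$. In this section we study norms of Eilenberg--Mac Lane spectra.

Let $R=H\Z_{(2)}$ and $S[z]=\Sigma^\infty_+\N$. We make $R$ a commutative $S[z]$-algebra by $z\mapsto 2$. With the trivial action, $S[z]$ is also a genuine commutative $C_2$-ring. Its counit $NS[z]\to S[z]$ is induced by the addition $\N^2\to\N$, so the norm of $z$ is $z^2$. We fix
$$\cR=NR\wedge_{NS[z]}S[z],\qquad\Lambda=\cR^e=R\wedge_{S[z]}R,$$
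and let $\cN$ be the corresponding relative norm.

The ring $\Lambda$ is connective with $\pi_0\Lambda=\Z_{(2)}$, and $\Phi\cR=H\Z_{(2)}[\sqrt2]$. A $\Lambda$-module with a single homotopy group is determined by that group. Hence $\Phi\cR\simeq R\vee R$ as a $\Lambda$-module, and naturally in $M$,
\begin{equation}\label{two}
\Phi\cN M\simeq(R\wedge_\Lambda M)\vee(R\wedge_\Lambda M).
\end{equation}

\begin{lem}\label{base}
For any spectrum $X$, the kernel of the map
$$\pi_{d,w}(NR\wedge NX)\longrightarrow\pi_{d,w}(\cR\wedge NX)=\pi_{d,w}(\cN(\Lambda\wedge X))$$
is annihilated by $a$.
\end{lem}
{\bf Proof.} As a $C_2$-space with an action of $\N^2$, the set $\N$ is equivalent to $\{(x,y)\in\R^2_{\ge 0}:x+y\in\N\}$. This space is obtained from $\N^2$ by attaching $\N^2\times D(L)$ along $\N^2\times C_2$, where $D(L)$ is the unit disc. So the map from the fiber of $NS[z]\to S[z]$ to $NS[z]$ factors through an induced module. The same is then true for $NR\wedge NX\to\cR\wedge NX$.
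\hfill$\square$

\medskip

We recall the following facts about $\THH=\THH(\F_2)$ from \cite{HM} and \cite[Section IV.4]{NS}. As a Borel $\S^1$-spectrum, it is an algebra over $H\Z$ with trivial action, and
$$\pi_*\THH^{h\S^1}=\Z^\wedge_2[u,v]/(uv-2),\qquad |u|=2,\quad|v|=-2,$$
where $v$ is the Euler class. The Frobenius map $\Phi\THH\to\THH^{tC_2}$ is the connective cover.

\begin{lem}\label{quad}
Let $V$ be an $\F_2$-vector space. If $d\ge p$ and $w\ge 2p+8$, then $a^{11}$ annihilates $\pi_{d,w}(\cN E^pHV)$.
\end{lem}
{\bf Proof.} By the formulas for norms of suspensions and wedges, we may take $p=0$ and $V=\F_2$. Write $F=H\F_2$.

The map $S[z]\to S$ with $z\mapsto 0$ is a map of genuine commutative rings, and it exhibits $S$ as the cofiber of $z$. Base change along it takes $R$, $\cR$ and $\Lambda$ to $F$, $NF$ and $F\wedge F$. Hence
$$\cN R/z\simeq NF\wedge_{N(F\wedge F)}NF,$$
where one structure map is the counit and the other is the norm of the multiplication. This is the tensor of $F$ with the join $C_2*C_2$, that is, with the antipodal circle. It is therefore the genuine $C_2$-spectrum underlying $\THH$ \cite{ABG}.

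Let $d\ge 0$. By the statement on the Frobenius map, $\pi_{d,w}(\THH)$ agrees with the corresponding group for homotopy fixed points. If $d-w$ is even, the Thom isomorphism identifies it with the part of degree $w$ in
$$\pi_*\THH^{hC_2}=\Z^\wedge_2[u,v]/(uv-2,\,2v),$$
and identifies $a^2$ with $v$. Since $v^2u=0$, the operator $a^4$ is zero if also $w\ge 1$. So, whatever the parity, $a^5$ annihilates $\pi_{d,w}(\cN R/z)$ for $w\ge 2$. Consequently $a^{10}$ annihilates $\pi_{d,w}(\cN R/z^2)$ for $w\ge 7$.

Finally, apply (\ref{filt}) to $R\xrightarrow{z}R\to F$. The norm of $z$ is $z^2$, so for any $y\in\pi_{d,w}(\cN F)$ the class $ay$ lifts to $\pi_{d,w-1}(\cN R/z^2)$. This gives the assertion.
\hfill$\square$

\medskip

Next, we describe $\Lambda$-modules algebraically. Let $\Gamma=\Z_{(2)}[x]$ be the Hopf algebra on a primitive generator of weight one. Write $\Gamma_{<p}$ for the subcomodule spanned by the $x^i$ with $i<p$. For a weight-graded $\Gamma$-comodule $C$, let
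$$\Omega(C)=\bigoplus_{s\ge 0}\bar\Gamma^{\otimes s}\otimes C$$
be the reduced cobar complex. An element of length $s$ and weight $\mu$ is given the homological degree $2\mu-s$. The cohomology in length $s$ and weight $\mu$ is denoted by $H^s(C)_\mu$. The complex $\Omega(C)$ is a module over the differential graded algebra $\Omega=\Omega(\Z_{(2)})$. We identify differential graded algebras and modules with algebras and modules over $R$ \cite{Sh}.

The next lemma restates the relative form of B\"okstedt's theorem; compare \cite{KN}.

\begin{lem}\label{cobar}
There is an equivalence $\Omega\simeq\Lambda$ of associative $R$-algebras.
\end{lem}
{\bf Proof.} The bar construction $R\wedge_\Lambda R$ is $\THH(\Z_{(2)}/S[z])$. Its homotopy ring is polynomial over $\Z_{(2)}$ on a class of degree two. This is proved after completion in \cite[Section 11]{BMS} and \cite{KN}, and completion is harmless because the groups are finitely generated.

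Let $\Lambda'$ be the free $E_2$-algebra over $R$ on a class of degree one. A generator of $\pi_1\Lambda$ gives a map $\Lambda'\to\Lambda$. The bar construction on $\Lambda'$ is the free associative algebra on a class of degree two. So the map is an equivalence on bar constructions, and hence an equivalence, both algebras being connected.

Now $\Lambda'$ is graded by weight, and the weight $\mu$ part of its bar construction is $E^{2\mu}R$. A graded coalgebra concentrated in degree twice the weight is determined by its homotopy coalgebra, which here is $\Gamma$. Since $\Lambda'$ is the cobar construction on its bar construction, $\Lambda'\simeq\Omega$.
\hfill$\square$

\medskip

Let $q$ be a power of two. The coalgebra $\F_2[x]$ is the tensor product of the exterior coalgebras on the elements $x^{2^i}$. Therefore
\begin{equation}\label{block}
H^*(\Gamma_{<q}\otimes\F_2)=\F_2[\,h_i:2^i\ge q\,],
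\end{equation}
where $h_i$ has length one and weight $2^i$. This is zero in length $s$ and weight $\mu$ unless $q$ divides $\mu$ and $sq\le\mu$.

We shall use the following remark without comment. Let $C$ be free over $\Z_{(2)}$ and let $A$ be an abelian group annihilated by a power of two. Then $A$ has a finite filtration with $\F_2$-vector spaces as quotients, so $H^s(C\otimes\F_2)_\mu=0$ implies $H^s(C\otimes A)_\mu=0$.

Put $T=\Omega(\Gamma_{<q})$. This $\Lambda$-module has one cell in each of the dimensions $0,2,\ldots,2q-2$. Let $\iota:\Lambda\to T$ be its bottom cell. By (\ref{block}), the homotopy of $T$ is sparse. On the other hand, little is lost by passing to $T$:

\begin{lem}\label{retr}
There is a map $\varrho:\cN(T\wedge_\Lambda M)\to\cN M\wedge S^{4qL}$, natural in the $\Lambda$-module $M$, such that $\varrho\circ\cN(\iota\wedge M)=a^{4q}$.
\end{lem}
{\bf Proof.} Since $\cN$ is monoidal, it suffices to treat $M=\Lambda$. Let $Y$ be $\cR$ or $\cN T$. It is a dualizable $\cR$-module, and $Y^e$ has $\Lambda$-cells of dimension at most $4q-4$. As $\Lambda$ is connective, the map
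$$[Y,\cR\wedge S^{cL}]_\cR\longrightarrow[Y,\cR\wedge S^{(c+1)L}]_\cR$$
is bijective for $c\ge 4q$. Passing to the colimit, we obtain
$$[Y,\cR\wedge S^{4qL}]_\cR\cong[\Phi Y,\Phi\cR]_{\Phi\cR}.$$
The complex $R\wedge_\Lambda T=\Gamma_{<q}$ has zero differential. Hence $\Phi\cN(\iota)$ has a left inverse, and we take $\varrho$ to be the corresponding map.
\hfill$\square$

\medskip

Let $A$ be an abelian group with $2^eA=0$, where $e\ge 1$, and let $SA$ be its Moore spectrum. Put $M=\Lambda\wedge SA=\Omega(A)$, and write $M_{\ge j}$ for the submodule of weights at least $j$. The result of this section is

\begin{prop}\label{layer}
Let $q$ be a power of two, and let $d,w,j,j'$ be integers with
$$d\ge w,\qquad q^3\ge 12ew^2,\qquad 1\le j'\le j\le(w-6q)/4.$$
If an integer $\lambda$ annihilates the map
\begin{equation}\label{alg}
\pi_d(R\wedge_\Lambda M_{\ge j})\longrightarrow\pi_d(R\wedge_\Lambda M_{\ge j'}),
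\end{equation}
then it annihilates the map $\bar\pi_{d,w}(NHA)\to\bar\pi_{d,4j'-7q}(NHA)$ given by a power of $a$.
\end{prop}
{\bf Proof.} The hypotheses give $w>6q$, whence $q^2>72w$ and $q>8$. Since $\Phi NHA=HA$ and $d>0$, we may replace $\bar\pi$ by $\pi$. Take a class in $\pi_{d,w}(NHA)$ and let $y\in\pi_{d,w}(\cN M)$ be its image. By Lemma \ref{base}, it suffices to show that $\lambda y$ maps to zero in $\pi_{d,4j'-6q}(\cN M)$.

Put $U=T\wedge_\Lambda M=\Omega(\Gamma_{<q}\otimes A)$ and $r=\lfloor w/2\rfloor-q$. By (\ref{block}), the homotopy of $U$ lies in degrees $2cq-s$ with $0\le s\le c$. If such a degree is less than $r$, then $c<w/2q$. So there are at most $(w/2q+1)^2\le(w/q)^2$ such degrees. Each homotopy group is annihilated by $2^e$. Hence the connective cover $\tau_{\ge r}U\to U$ is a composite of at most $ew^2/q^2\le q/12$ maps, each with cofiber of the form $E^pHV$, where $p<r$ and $V$ is an $\F_2$-vector space.

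We lift the image of $y$ in $\cN U$ through these maps in turn. By Lemmas \ref{quad} and \ref{lift}, each lift is possible after multiplication by $a^{12}$. Lemma \ref{quad} does apply, because $d\ge p$ and the second index never drops below $w-q\ge 2p+8$. Thus the image of $a^qy$ in $\cN U$ comes from $\pi_{d,w-q}(\cN\tau_{\ge r}U)$.

The homotopy of $M/M_{\ge j}$ lies in degrees at most $2j-2$. So that of $T\wedge_\Lambda(M/M_{\ge j})$ lies in degrees at most $2j+2q-4<r$. Hence $\tau_{\ge r}U\to U$ factors through $T\wedge_\Lambda M_{\ge j}$. Applying $\varrho$, we find that $a^{5q}y$ is the image of a class
$$y_1\in\pi_{d,w-5q}(\cN M_{\ge j}).$$

By the hypothesis on (\ref{alg}) and by (\ref{two}), $\lambda y_1$ maps to zero in $\pi_d(\Phi\cN M_{\ge j'})$, and therefore in $\pi_d(\Phi\cN U_{\ge j'})$. By (\ref{block}), the homotopy of $U_{\ge j'}$ lies in degrees at least $2j'-j'/q$. Since $j'<q^2$, the spectrum $(\cN U_{\ge j'})^e$ is $(4j'-2q)$-connected. We have $4j'-2q\le w-5q$, so (\ref{Phi}) shows that $\lambda y_1$ maps to zero in $\pi_{d,4j'-2q}(\cN U_{\ge j'})$.

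It follows that $\lambda y$ maps to zero in $\pi_{d,4j'-2q}(\cN U)$. A second application of $\varrho$ completes the proof.
\hfill$\square$

\section{Proof of Theorem \ref{main}, part II}

First we study the map (\ref{alg}). For $1\le j\le\mu$, put
$$B^s_\mu(j)=H^s\big((\Gamma/\Gamma_{<\mu-j+1})\otimes A\big)_\mu,$$
which is zero for $s<0$. Resolve $R$ by the acyclic cobar construction $\Gamma\otimes\Omega$. Then the weight $\mu$ part of $R\wedge_\Lambda M_{\ge j}$ is the weight $\mu$ part of the cobar complex of $\Gamma_{<\mu-j+1}\otimes A$. The comodule $\Gamma\otimes A$ has no cohomology in positive weights. So, for $1\le j\le d/2$,
\begin{equation}\label{sum}
\pi_d(R\wedge_\Lambda M_{\ge j})\cong\bigoplus_{2\mu>d}B^{2\mu-d-1}_\mu(j).
\end{equation}
On each summand, (\ref{alg}) is induced by the quotient map of comodules. It therefore factors through $B^{2\mu-d-1}_\mu(l)$ for every $l$ with $j'\le l\le j$, and we may choose a different $l$ for each weight.

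\begin{lem}\label{van}
Let $1\le l\le\mu$, and let $2^b$ be the largest power of two dividing $\mu$.

{\em (1)} Let $q$ be a power of two dividing $\mu-l+1$. If $q\nmid\mu$ or $sq\ge l$, then $B^s_\mu(l)=0$.

{\em (2)} If $2^b<l\le 2^{b+1}$ and $s\le 1$, then $B^s_\mu(l)=0$.

{\em (3)} If $\mu=2^b$ and $1\le c\le b$, then $2^c$ annihilates $B^s_\mu(2^{b-c}+1)$.
\end{lem}
{\bf Proof.} (1) Filter $\Gamma/\Gamma_{<\mu-l+1}$ with quotients $\Gamma_{<(p+1)q}/\Gamma_{<pq}$, where $pq\ge\mu-l+1$. Modulo $2$ the element $x^q$ is primitive, so each quotient is a copy of $\Gamma_{<q}$ with weights raised by $pq$. By (\ref{block}), it contributes only if $q$ divides $\mu$ and $sq\le\mu-pq<l$.

(2) By (1) with $q=2^{b+1}$, the group $B^s_\mu(2^b+1)$ is zero. The kernel of $\Gamma/\Gamma_{<\mu-l+1}\to\Gamma/\Gamma_{<\mu-2^b}$ is filtered by the trivial comodules on $x^{\mu-p}$, where $2^b<p<l$. Such a $p$ is positive and not a power of two. So $H^s(\F_2)_p=0$ for $s\le 1$, by (\ref{block}) with $q=1$.

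(3) Put $q=2^{b-c}$ and $C=\Gamma_{<\mu}/\Gamma_{<\mu-q}$. As in (1), $H^*(C\otimes\F_2)_\mu$ is one-dimensional and lies in length one. So the weight $\mu$ part of $\Omega(C)$ is equivalent to $\Z_{(2)}$ in length one. The weight $\mu$ part of $\Omega(\Gamma/\Gamma_{<\mu-q})$ has just one further generator $x^\mu$, with coboundary
$$\pm\sum_{p=1}^q\binom{\mu}{p}[x^p]\,x^{\mu-p}.$$
This is $2^c$ times a cocycle which reduces to $[x^q]x^{\mu-q}$ modulo $2$. The reduction is not a coboundary, since $C$ has no element of weight $\mu$. So the whole complex is equivalent to $\Z_{(2)}\xrightarrow{2^c}\Z_{(2)}$, and tensoring with $A$ gives (3).
\hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{main}.} Put
$$m=n+k,\qquad K=k+2,\qquad h=\lfloor k/2\rfloor+2\le K.$$
Let $Y$ be the cofiber of $2^K:X\to X$. Its homotopy groups are annihilated by $2^K$, because $K\ge 2$. Let $X_i$ be the fiber of $X\to\tau_{<i}Y$. Then $X_0=X$, and there are cofiber sequences
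\begin{equation}\label{tower}
X_{i+1}\longrightarrow X_i\longrightarrow E^iH\pi_iY,\qquad
X\longrightarrow X_h\longrightarrow\tau_{\ge h}Y.
\end{equation}
The composite $X\to X_h\to X$ is multiplication by $2^K$.

Take $y\in\bar\pi_{m,k+t}(NX)$. We construct integers $k+t=w_0\ge w_1\ge\cdots\ge w_h$, integers $\lambda_i$ and real numbers $\theta_i\in[1/4,1]$ with two properties:

\medskip

(a) the image of $\lambda_0\cdots\lambda_{i-1}y$ in $\bar\pi_{m,w_i}(NX)$ lifts to $\bar\pi_{m,w_i}(NX_i)$;

(b) $w_{i+1}\ge(1-0.08/K)\,\theta_iw_i$.

\medskip

Among the integers $\mu$ with $m-K\le 2\mu\le m+1000K$, let $\mu_0$ be the one divisible by the largest power of two, and call that power $2^b$. Put
$$s_i=2\mu_0-m+i-1.$$
We shall have $\theta_i=1$ if $s_i<0$, and $\theta_i\ge 1-2/s_i$ if $s_i\ge 3$. The $s_i$ are consecutive integers, so any product $\theta_0\cdots\theta_{i-1}$ is at least
$$4^{-3}\prod_{s=3}^{K+2}\Big(1-\frac2s\Big)=\frac1{32(K+1)(K+2)}\ge\frac1{96K^2}.$$
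Hence (b), for the preceding steps, gives at each stage
\begin{equation}\label{size}
w_i\ge 0.92\,t\,\theta_0\cdots\theta_{i-1}\ge 10^{12}K^4.
\end{equation}

Suppose that $w_i$ has been constructed and $i<h$. By (\ref{tower}), the obstruction to the next lift lies in
$$\bar\pi_{d,w}(NHA),\qquad\mbox{where}\quad d=m-i,\quad w=w_i-2i,\quad A=\pi_iY.$$
Here $d\ge w$, since $w_i\le k+t\le m$. Let $q$ be the power of two with $w_i/2000K<q\le w_i/1000K$. By (\ref{size}), $q^3\ge 12Kw^2$ and $q>1001K$. Put $j=\lfloor(w-6q)/4\rfloor$. Then
$$0.96\,w_i\le w_i-7q\le 4j\le w_i.$$

Consider a summand $B^s_\mu$ of (\ref{sum}) with $\mu\ne\mu_0$. If $s\ge 1000K$, then $sq\ge j$. If $s<1000K$, then $m-K\le 2\mu\le m+1000K$, so $q\nmid\mu$ by the choice of $\mu_0$. In both cases Lemma \ref{van}.(1) gives $B^s_\mu(l)=0$ for some $l$ with $j-q<l\le j$.

For the weight $\mu_0$ we choose an integer $l_i$ with $j/4\le l_i\le j$, and an integer $\lambda_i$ annihilating $B^{s_i}_{\mu_0}(l_i)$. We then put $\theta_i=l_i/j$. There are five cases, and $\lambda_i=1$ in the first four.

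\medskip

\noindent{\bf I.} {\em $s_i<0$.} There is no such summand, and we take $l_i=j$.

\medskip

\noindent{\bf II.} {\em $s_i\ge 3$.} Note that $s_i\le 1001K<j$. Let $q'$ be the least power of two with $s_iq'\ge j$. By Lemma \ref{van}.(1), we can take $l_i$ with $j-q'<l_i\le j$. Then $\theta_i\ge 1-2/s_i$.

\medskip

\noindent{\bf III.} {\em $s_i=2$.} Let $q'$ be the largest power of two with $2q'\le j$. By Lemma \ref{van}.(1), we can take $l_i$ with $q'<l_i\le 2q'$.

\medskip

If $s_i$ is $0$ or $1$, then $2\mu_0=m+1-i+s_i$ lies in $I(n,k)$, because $0\le i\le\lfloor k/2\rfloor+1$. So under the hypothesis of (1) we are in case IV below. Under that of (2) we are in case IV or case V.

\medskip

\noindent{\bf IV.} {\em $s_i\in\{0,1\}$ and $2^{b+1}\le 2t/5$.} Suppose for the moment that $j>2^b$. If $j\le 2^{b+1}$, take $l_i=j$. If $2^{b+1}<j\le 2^{b+2}$, take $l_i=2^{b+1}$. Both choices are allowed by Lemma \ref{van}.(2). If $j>2^{b+2}$, Lemma \ref{van}.(1) with the power $2^{b+1}$ provides $l_i>j-2^{b+1}$. Thus $\theta_i\ge 1/2$, and either $\theta_i=1$ or $l_i\ge 2^{b+1}$.

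It remains to check that $j>2^b$. If all the preceding $\theta$'s equal one, (\ref{size}) gives $j\ge 0.22\,t>2^b$. Otherwise $s_i=1$ and $l_{i-1}\ge 2^{b+1}$. Then (b) gives $w_i\ge 0.92\cdot 4l_{i-1}$, whence $j\ge 0.88\,l_{i-1}>2^b$.

\medskip

\noindent{\bf V.} {\em $s_i\in\{0,1\}$, $t=n-1$ and $\mu_0=2^b$.} By Lemma \ref{van}.(3), we can take
$$\lambda_i=2^{s_i+2},\qquad l_i=\mu_0/\lambda_i+1,$$
provided that $j/4\le l_i\le j$. If $s_i=0$, this follows from $0.22\,t\le j\le m/4$ and $m-K\le 2\mu_0\le m+2$. If $s_i=1$ and $i=0$, it follows from the same bounds on $j$ and from $2\mu_0=m+2$. If $s_i=1$ and $i>0$, it follows from $0.88\,l_{i-1}\le j\le l_{i-1}=\mu_0/4+1$.

\medskip

Now put $j'=l_i-q$ and $w_{i+1}=4j'-8q$. By the above choices, $\lambda_i$ annihilates the map (\ref{alg}). Proposition \ref{layer} and Lemma \ref{lift} give a lift to $NX_{i+1}$ with second index $4j'-7q+2i-1\ge w_{i+1}$. This proves (a) for $i+1$. Since $\theta_i\ge 1/4$, we also have
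$$w_{i+1}=4l_i-12q\ge\theta_iw_i-19q\ge(1-0.076/K)\,\theta_iw_i,$$
which proves (b). The induction is complete.

Let $\lambda=\lambda_0\cdots\lambda_{h-1}$. It equals $1$ in (1) and divides $4\cdot 8=32$ in (2). By (a) and (\ref{size}), the image of $\lambda y$ in $\bar\pi_{m,k+2}(NX)$ lifts to $NX_h$. Since $2h>k+2$, the group $\bar\pi_{m,k+2}(N\tau_{\ge h}Y)$ is zero. So, by (\ref{tower}) and Lemma \ref{lift},
$$a^{t-1}\lambda y=N(2^K)\,y'\quad\mbox{for some}\ y'\in\bar\pi_{m,k+1}(NX).$$
In the Burnside ring, $N(2^K)=2^K+\binom{2^K}{2}[C_2]$, and $a[C_2]=0$. Hence $a^t\lambda y=2^Kay'$, which is zero by Lemma \ref{tors}.
\hfill$\square$

\bigskip

The exceptions in Theorems \ref{susp} and \ref{Gott} cannot be removed. For $n\equiv 5\ (\bmod\ 8)$, the class ${i_n}_*\nu$ is non-zero, by (\ref{Wh}), James periodicity and the fact that $[\iota_{21},\nu_{21}]\ne 0$ \cite{GM}. But $[\iota_n,\nu_n]=0$ for $n=2^i-3$ by \cite{M2}, so $\pi_{2n+3}(\S^n)\to\pi^S_{n+3}$ is not onto for these $n$ when $i\ge 4$. The table compares the exceptional families of \cite{GM} with the values of $c$ left open by Theorem \ref{Gott}.

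\begin{center}
\begin{tabular}{||c|c|c|c||}\hline\hline
$k$&$\alpha$&$[\iota_n,\alpha]=0$ for&$k/2\le c\le k+2$\\ \hline\hline
$3$&$\nu_n$&$n=2^i-3$&$2\le c\le 5$\\ \hline
$6$&$\nu^2_n$&$n=2^i-5$&$3\le c\le 8$\\ \hline
$9$&$\eta^2_n\sigma_{n+2}$&$n=2^i-7$&$5\le c\le 11$\\ \hline\hline
\end{tabular}
\end{center}

\end{document}
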